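\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{maintheorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{hyp}{Hypothesis}
\newtheorem{rem}{Remark}

\title{\LARGE\bf Soliton resolution for the one-dimensional EPDiff equation\\ via time-varying weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the long-time behavior of the one-dimensional EPDiff equation with nonnegative momentum, for pulse shapes $G$ such that $-G'$ is log-concave on the half-line. This class contains the Gaussian kernel, the triangular kernel and the kernels of all the Sobolev metrics $H^n$. Every solution converges, uniformly and in the energy norm, to a sum of traveling copies of $G$ ordered by height, and their number is infinite if the initial momentum has no atom. Fringer and Holm conjectured this behavior in 2001. To our knowledge it had been proven only for the integrable Camassa--Holm kernel. We view the equation as a collective dynamics model with time-varying weights, and prove that the energy of the rightmost portion of any prescribed mass is nondecreasing in time.
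\end{abstract}

\section*{Introduction}

Solutions of many nonlinear wave equations are observed to split, after a long time, into solitary waves that no longer interact. This phenomenon is called \emph{soliton resolution}. For integrable equations it can be read from the spectral data. Without integrability, proofs that apply to large data are rare.

A family on which the role of integrability can be tested is
\begin{equation}\label{eq:epdiff}
\partial_t\mu_t+\partial_x(u\,\mu_t)=-(\partial_x u)\,\mu_t,\qquad u(t,\cdot)=G*\mu_t ,
\end{equation}
where $G$ is an even function with $G(0)=1$ and $\mu_t$ is the momentum. This is the one-dimensional \emph{EPDiff equation}. It describes the geodesics of the diffeomorphism group for the right-invariant metric with kernel $G$ \cite{HM05}. For $G(x)=e^{-|x|}$ it is the integrable Camassa--Holm equation \cite{CH93}, while Gaussian and Sobolev kernels are the usual choices in shape analysis \cite{Y10}. For any kernel, $\mu_t=c\,\delta_{ct}$ is a solution. The corresponding wave $u=c\,G(x-ct)$ is called a \emph{pulson}.

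Fringer and Holm \cite{FH01} observed numerically that confined initial data break up into pulsons sorted by height, whether or not the equation is integrable. They conjectured that pulsons dominate the initial value problem for most pulse shapes (see also \cite{HS03,HM05}). The rigorous results we know of concern the exponential kernel. For the Camassa--Holm equation, finitely many pulsons were treated in \cite{BSS00}, and Eckhardt and Teschl \cite{ET13} proved the resolution for measure-valued momentum, as conjectured by McKean \cite{McK03}. Both works use inverse spectral theory. Other results describe solutions close to given solitary waves \cite{CS00,Mol18,CLLW26}, or solutions that are assumed to stay localized \cite{Mol19}. We know of no proof of the resolution for any other kernel.

Our starting point is the work of Pouradier Duteil \cite{PD22} on agents that carry both a position and a weight. There, weight is exchanged according to a skew-symmetric rule, so that weights stay positive and their sum is conserved. Agents with the same position can be grouped or split without affecting the dynamics, and the weighted empirical measure solves a transport equation with source. Equation \eqref{eq:epdiff} is of this type, with the exchange rule $-G'(x-y)$. When $G$ is bell-shaped, this rule has an additional feature: weight always passes from an agent to the agents ahead of it. We split the momentum into a continuum of such agents and use this one-way exchange to prove the following.

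\begin{theorem}\label{th:main}
Assume that $G$ decreases from $1$ to $0$ on $[0,\infty)$ and that $-G'$ is log-concave there (Hypothesis \ref{hyp:G}). Let $\mu_t$ be a solution to \eqref{eq:epdiff} whose initial datum is a nonzero, nonnegative, finite measure. Then there exist finitely or infinitely many heights $c_1\ge c_2\ge\dots>0$ and positions $x_j(t)$, with $x_j(t)/t\to c_j$, such that
\[
\lim_{t\to\infty}\Big\|u(t,\cdot)-\sum_j c_j\,G(\cdot-x_j(t))\Big\|_{L^\infty(\R)}=0 .
\]
\end{theorem}

The convergence also holds in the energy norm when $G$ is positive definite. No smallness, regularity or decay of the initial measure is required, except that for kernels with a non-Lipschitz $-G'$ we construct solutions only for bounded densities. If $\mu_0$ has no atom, the number of pulsons is infinite (Theorem \ref{th:number}).

The main new ingredient is a monotonicity formula (Theorem \ref{th:mono}): for every $p$, the energy of the rightmost portion of mass $p$ can only increase. Its dissipation forces any two agents either to merge or to stop interacting, and its limit determines the heights $c_j$. The formula is in the spirit of the monotone partial sums that sort the Toda lattice \cite{Mos75} and of Glimm's interaction potential \cite{G65}. The growth of the weight of a leading atom was used by Molinet \cite{Mol18,Mol19} for the exponential kernel.

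Our result leaves some questions open. We do not treat momenta that change sign, or kernels with heavy tails. When there are infinitely many pulsons, we show that they carry all the energy, but we do not know whether they carry all the momentum. We also do not prove that the heights are distinct.

Section 1 presents the particle system and the hypothesis on the kernel, and Section 2 fixes the notation. In Section 3 we pass to a continuum of agents and establish the monotonicity formula. The resolution is proven in Section 4, and Section 5 gives examples. Well-posedness is deferred to the Appendix.

\section{Microscopic Model}

We make the following assumption throughout.

\begin{hyp}\label{hyp:G}
$G(x)=\int_{|x|}^\infty g(r)\,dr$, where $g:[0,\infty)\to[0,\infty)$ is log-concave and $\int_0^\infty g=1$. There exists $r_0\in(0,\infty]$ such that $g$ is continuous on $[0,r_0)$, positive on $(0,r_0)$ and zero on $[r_0,\infty)$.
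\end{hyp}

An integrable log-concave function is bounded and unimodal, and it decays exponentially. Hence $g$ has bounded variation, $G$ is Lipschitz, and there are $C,\kappa>0$ such that
\begin{equation}\label{eq:decay}
G(r)+g(r)\le Ce^{-3\kappa r}\qquad\text{for all } r\ge0 .
\end{equation}
We set $k:=1-G$. Apart from these facts, log-concavity enters only through the next inequality.

\begin{lemma}\label{lem:Lambda}
For all $a,r\ge0$,
\[
\Lambda(a,r):=g(r)\big(G(a)-G(a+r)\big)-k(r)\,g(a+r)\ \ge\ 0 .
\]
\end{lemma}

\begin{proof}
We have $\Lambda(a,r)=\int_0^r\big(g(r)g(a+s)-g(s)g(a+r)\big)\,ds$. The points $r$ and $a+s$ lie in $[s,a+r]$ and have the same sum as its endpoints. The integrand is therefore nonnegative by log-concavity.
\end{proof}

For the Camassa--Holm kernel, $\Lambda$ vanishes identically.

Consider now $N$ agents with positions $x_1\ge\dots\ge x_N$ and weights $m_i>0$, evolving by
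\begin{equation}\label{eq:micro}
\dot x_i=\sum_{j=1}^N m_j\,G(x_i-x_j),\qquad
\dot m_i=m_i\sum_{j=1}^N m_j\,\sgn(j-i)\,g(|x_i-x_j|).
\end{equation}
When the positions are distinct, the exchange rate equals $-G'(x_i-x_j)$, and \eqref{eq:micro} is the $N$-pulson system of \cite{FH01}. It was used as a particle method in \cite{CLP12}. We let the indices, rather than the positions, decide the direction of the exchange. The rule is then skew-symmetric, and exchanges between agents with the same position cancel in their total weight. Thus agents can be grouped and split as in \cite{PD22}, even when $G$ has a corner at the origin.

\begin{rem}
Take $N=2$ and $d=x_1-x_2$, so that $\dot m_1=g(d)m_1m_2$ and $\dot d=(m_1-m_2)k(d)$. Fix $p\in(m_1,m_1+m_2)$. The rightmost portion of mass $p$ consists of the first agent and a part $p-m_1$ of the second. Its energy is $p^2-2m_1(p-m_1)k(d)$, and
\[
\frac{d}{dt}\big[m_1(p-m_1)k(d)\big]=-m_1^2\,(m_1+m_2-p)\,g(d)\,k(d)\le0 .
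\]
Theorem \ref{th:mono} extends this computation to arbitrary measures.
\end{rem}

\section{Notations and distances}

Let $\mu$ be a nonnegative measure on $\R$ with mass $P\in(0,\infty)$. A \emph{quantile function} of $\mu$ is a nonincreasing map $Q:(0,P)\to\R$ that sends the Lebesgue measure to $\mu$. We call $p\in(0,P)$ a \emph{level}. Small levels correspond to positions far to the right.

The \emph{energy} of a finite signed measure $\nu$ is
\[
E(\nu):=\iint G(x-y)\,d\nu(x)\,d\nu(y).
\]
If $G$ is positive definite, then $\|G*\nu\|_G:=E(\nu)^{1/2}$ is the \emph{energy norm}. The Bounded Lipschitz distance $\rho(\mu,\nu)$ is the supremum of $\int f\,d(\mu-\nu)$ over the $1$-Lipschitz functions $f$ with $|f|\le1$.

For $\ell\in(0,r_0)$, the \emph{cells} of length $\ell$ are the intervals $[i\ell,(i+1)\ell)$, $i\in\mathbb Z$. If $m_i$ denotes the mass that a nonnegative measure $\mu$ gives to the $i$-th cell, then
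\begin{equation}\label{eq:cells}
E(\mu)\ge G(\ell)\sum_i m_i^2,\qquad \|G*\mu\|_{L^\infty}\le C_\ell\,\sup_i m_i .
\end{equation}
The letters $C$ and $\gamma$ denote positive constants that do not depend on time.

\section{Macroscopic Model}

We replace the index $i$ in \eqref{eq:micro} by a continuous label $\sigma\in(0,P)$. An atom of the initial measure is thereby split into an interval of agents with the same position. Concentrated measures are handled in a similar way in \cite{HR07}.

\begin{definition}\label{def:sol}
Let $\mu_0$ have mass $P$ and quantile function $Q_0$. Consider Borel functions $X$ and $w>0$ on $\R\times(0,P)$, with $w$ bounded on bounded time intervals, and set
\[
S(\sigma,\sigma'):=\sgn(\sigma'-\sigma)\,g\big(|X(\sigma)-X(\sigma')|\big).
\]
The pair $(X,w)$ is a \emph{solution} if for every $\sigma$ it satisfies, in time-integrated form,
\begin{equation}\label{eq:labels}
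\begin{cases}
\displaystyle\dot X(\sigma)=\int_0^P G\big(X(\sigma)-X(\sigma')\big)\,w(\sigma')\,d\sigma', & X(0,\cdot)=Q_0,\\[3mm]
\displaystyle\dot w(\sigma)=w(\sigma)\int_0^P S(\sigma,\sigma')\,w(\sigma')\,d\sigma', & w(0,\cdot)=1 .
\end{cases}
\end{equation}
We then define $\mu_t:=X(t,\cdot)\#\big(w(t,\sigma)\,d\sigma\big)$ and $u(t,\cdot):=G*\mu_t$, and we also call $\mu_t$ a solution.
\end{definition}

Dots denote time derivatives at fixed labels. Identities involving them hold for almost every $t$.

\begin{prop}\label{prop:wp}
If $g$ is Lipschitz, or if $\mu_0$ has a bounded density, there exists a unique solution.
\end{prop}

The proof is given in the Appendix. The results below hold for every solution and do not use uniqueness.

\subsection{Properties of the model}

\begin{prop}\label{prop:basic}
Every solution has the following properties.
\begin{enumerate}[(i)]
\item $\int_0^Pw\,d\sigma=P$, $\ 0\le\dot X\le P$ and $|\dot w|\le\|g\|_\infty P\,w$.
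\item $X(t,\cdot)$ is the image of $Q_0$ under the flow of $u$. In particular it is nonincreasing.
\item $\mu_t$ is a weak solution to \eqref{eq:epdiff}, where $\partial_xu=G'*\mu_t$, with $G'(x)=-\sgn(x)g(|x|)$ and $G'(0)=0$.
\item The energy $E:=E(\mu_t)$ is constant and positive.
\item The pair $\big(-X(-t,P-\sigma),\,w(-t,P-\sigma)\big)$ is a solution with the reflected initial datum.
\end{enumerate}
\end{prop}

\begin{proof}
Point (i) follows from the skew-symmetry of $S$. Point (ii) holds because $\dot X=u(t,X)$ and $u(t,\cdot)$ is Lipschitz with constant $\|g\|_\infty P$. For $f\in C_c^1(\R)$, skew-symmetry gives
\[
\frac{d}{dt}\int f\,d\mu_t=\int uf'\,d\mu_t+\iint_{x>y}\big(f(x)-f(y)\big)\,g(x-y)\,d\mu_t(x)\,d\mu_t(y),
\]
since pairs of agents with the same position do not contribute. This is (iii). Point (v) is checked by substitution.

For (iv) we make a slightly more general computation, which will be needed below. By (ii) and the chain rule for Lipschitz functions,
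\[
\frac{d}{dt}G\big(X(\sigma)-X(\sigma')\big)=-S(\sigma,\sigma')\big(\dot X(\sigma)-\dot X(\sigma')\big).
\]
Let $A$ be a set of labels, and let $u_A(\sigma)$ and $s_A(\sigma)$ be the two integrals in \eqref{eq:labels} restricted to $\sigma'\in A$. The agents of $A$ contribute $\int_As_Aw=0$ to the derivative of the mass of $A$. Writing primes for values at $\sigma'$, their contribution to the derivative of the energy of $A$ is
\begin{equation}\label{eq:internal}
\iint_{A\times A}\Big[-S(\sigma,\sigma')(u_A-u_A')+G(X-X')(s_A+s_A')\Big]ww'
=-2\int_As_Au_Aw+2\int_Au_As_Aw=0 .
\end{equation}
Taking $A=(0,P)$ shows that $E$ is constant. It is positive by \eqref{eq:cells}.
\end{proof}

\begin{rem}
Classical solutions with nonnegative integrable momentum solve \eqref{eq:labels}, by the method of characteristics. If $g$ is Lipschitz, $g(0)=0$ and $\mu_0$ is a compactly supported probability measure, then \cite{PD22} applies. In that case $\mu_t$ is the unique weak solution considered there, and it is the mean-field limit of \eqref{eq:micro}.
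\end{rem}

The \emph{level} of the agent $\sigma$ is $T(t,\sigma):=\int_0^\sigma w(t,\sigma')\,d\sigma'$. By Proposition \ref{prop:basic}, $T(t,\cdot)$ is a bi-Lipschitz increasing bijection of $(0,P)$, and the relation $Q_t(T(t,\sigma))=X(t,\sigma)$ defines a quantile function $Q_t$ of $\mu_t$. Writing $X_i=X(t,\sigma_i)$ and $w_i=w(t,\sigma_i)$, skew-symmetry gives
\begin{equation}\label{eq:flux}
\dot T(t,\sigma)=\iint_{\sigma_1<\sigma<\sigma_2}g(X_1-X_2)\,w_1w_2\,d\sigma_1d\sigma_2\ \ge\ 0 .
\end{equation}
The next lemma converts derivatives at fixed labels into derivatives at fixed levels.

\begin{lemma}\label{lem:levels}
Let $\chi\in C_c^\infty(0,P)$. Let $F(t,\sigma)$ be monotone in $\sigma$, and Lipschitz in $t$ uniformly in $\sigma$. Then
\[
\frac{d}{dt}\int_0^P\chi(T)\,F\,w\,d\sigma=\int_0^P\chi(T)\,\dot F\,w\,d\sigma-\int_0^P\chi(T)\,\dot T\,dF ,
\]
where $dF$ is the Stieltjes measure of $F(t,\cdot)$.
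\end{lemma}

\begin{proof}
Since $w=\partial_\sigma T$, we have $\partial_t(\chi(T)w)=\partial_\sigma(\chi(T)\dot T)$. The function $\chi(T)\dot T$ is Lipschitz and compactly supported in $\sigma$, so we can integrate by parts.
\end{proof}

\subsection{The monotonicity formula}

For $p_1<p_2$, let $d_t(p_1,p_2):=Q_t(p_1)-Q_t(p_2)\ge0$. We define
\[
h_t(p):=\int_0^pk\big(d_t(p_1,p)\big)\,dp_1,\qquad
\Delta_t(p):=\int_0^ph_t=\iint_{p_1<p_2<p}k\big(d_t(p_1,p_2)\big)\,dp_1dp_2 .
\]
The energy of the rightmost portion of mass $p$ is $p^2-2\Delta_t(p)$. The function $h_t$ is nondecreasing and $0\le h_t(p)\le p$, so $\Delta_t$ is convex and Lipschitz. We also introduce the \emph{dissipation}
\[
\D(t):=\int_{p_1<p_2<p_3<p_4}g\big(d_t(p_1,p_4)\big)\,k\big(d_t(p_2,p_3)\big)\,dp_1dp_2dp_3dp_4 .
\]

\begin{theorem}\label{th:mono}
For every $p\in[0,P]$, the function $t\mapsto\Delta_t(p)$ is nonincreasing on $\R$. Moreover,
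\[
\int_0^\infty\D(t)\,dt\le\frac{P^3}{6}.
\]
\end{theorem}

\begin{proof}
Fix a label $\sigma_3$ and let
\[
F(t,\sigma_3):=\Delta_t\big(T(t,\sigma_3)\big)=\iint_{\sigma_1<\sigma_2<\sigma_3}k(X_1-X_2)\,w_1w_2\,d\sigma_1d\sigma_2 .
\]
This is half the difference between the squared mass and the energy of the group $A=(0,\sigma_3)$. By \eqref{eq:internal}, the interactions inside $A$ do not contribute to $\dot F$.

It remains to account for the agents $\sigma_4>\sigma_3$. Set $r=X_1-X_2$ and $a=X_2-X_4$. Per unit weight, the agent $\sigma_4$ adds $g(a+r)$ to $\dot w_1/w_1$, adds $g(a)$ to $\dot w_2/w_2$, and adds $G(a+r)-G(a)$ to $\dot r$. Its contribution to the derivative of $k(r)w_1w_2$ is thus $w_1w_2$ times
\[
k(r)\big(g(a)+g(a+r)\big)-g(r)\big(G(a)-G(a+r)\big)=k(r)g(a)-\Lambda(a,r).
\]
By Lemma \ref{lem:Lambda},
\begin{equation}\label{eq:Fdot}
\dot F\le\iiint_{\sigma_1<\sigma_2<\sigma_3<\sigma_4}k(X_1-X_2)\,g(X_2-X_4)\,w_1w_2w_4\,d\sigma_1d\sigma_2d\sigma_4 .
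\end{equation}

Next, $\partial_{\sigma_3}F=h_t(T)\,w_3$, where $h_t(T)=\int_0^{\sigma_3}k(X(\sigma)-X_3)\,w(\sigma)\,d\sigma$. We multiply $h_t(T)$ by \eqref{eq:flux} and order the two labels that lie in $A$. This gives
\begin{equation}\label{eq:hT}
h_t(T)\,\dot T=\iiint_{\sigma_1<\sigma_2<\sigma_3<\sigma_4}\Big[k(X_1-X_3)\,g(X_2-X_4)+k(X_2-X_3)\,g(X_1-X_4)\Big]w_1w_2w_4\,d\sigma_1d\sigma_2d\sigma_4 .
\end{equation}
Since $X_2\ge X_3$, we have $k(X_1-X_3)\ge k(X_1-X_2)$. The first term of \eqref{eq:hT} therefore dominates the right-hand side of \eqref{eq:Fdot}. For $\chi\in C_c^\infty(0,P)$ with $\chi\ge0$, Lemma \ref{lem:levels} and the change of variables $p=T(t,\sigma)$ yield
\begin{align*}
\frac{d}{dt}\int_0^P\chi\,\Delta_t\,dp&=\int_0^P\chi(T)\big(\dot F-h_t(T)\dot T\big)\,w\,d\sigma\\
&\le-\int_{p_1<p_2<p_3<p_4}\chi(p_3)\,g\big(d_t(p_1,p_4)\big)\,k\big(d_t(p_2,p_3)\big)\,dp_1dp_2dp_3dp_4 .
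\end{align*}
As $\Delta_t$ is continuous in $p$, the first claim follows. Integrating in time and letting $\chi$ increase to $1$, we obtain $\int_0^\infty\D\le\int_0^P\Delta_0(p)\,dp\le P^3/6$.
\end{proof}

\section{Convergence to a train of pulsons}

The proof has two parts. We first show that the levels gather into clusters whose masses do not depend on time. We then compute the speeds of these clusters, which determines their order.

\subsection{Formation of clusters}

Let $\mathcal T:=\{0<p_1<p_2<P\}$.

\begin{prop}\label{prop:clusters}
There is a finite or countable family of disjoint open intervals of $(0,P)$, called \emph{clusters}, such that as $t\to\infty$:
\begin{enumerate}[(i)]
\item $d_t(p_1,p_2)\to0$ whenever $p_1$ and $p_2$ belong to the same cluster;
\item $G(d_t(p_1,p_2))\to0$ for almost every other pair $(p_1,p_2)\in\mathcal T$.
\end{enumerate}
\end{prop}

\begin{proof}
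\emph{Step 1. We show that}
\begin{equation}\label{eq:kG}
\lim_{t\to\infty}\iint_{\mathcal T}k(d_t)\,G(d_t)\,dp_1dp_2=0 .
\end{equation}
The function $\tilde g(r):=\inf_{s\ge0}\big(g(s)+|r-s|\big)$ is Lipschitz, satisfies $0\le\tilde g\le g$, and is positive on $(0,r_0)$. Let $\tilde\D\le\D$ be the dissipation with $\tilde g$ in place of $g$. Writing $\tilde\D$ as an integral over labels and using Proposition \ref{prop:basic}(i), we see that it is Lipschitz in time. It is integrable by Theorem \ref{th:mono}, hence $\tilde\D(t)\to0$.

Fix $[\theta,\theta']\subset(0,r_0)$, and take cells of a length $\ell$ such that $[\theta-2\ell,\theta'+2\ell]\subset(0,r_0)$. Say that two cells are \emph{partners} if they contain points whose distance lies in $[\theta,\theta']$. Let $m_i$ and $m_j$ be the masses of two partners at time $t$. We restrict the integral $\tilde\D$ to the quadruples with $p_1,p_2$ in the right cell and $p_3,p_4$ in the left one, and obtain $\tilde\D\ge\gamma\,m_i^2m_j^2$. Hence
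\[
m_im_j\le(m_i+m_j)\min(m_i,m_j)\le(m_i+m_j)\,(\tilde\D/\gamma)^{1/4}.
\]
Each cell has a bounded number of partners. Summing over them, the set of pairs with $d_t\in[\theta,\theta']$ has measure at most $C\tilde\D(t)^{1/4}$, which tends to $0$. Outside $[\theta,\theta']$, the product $kG$ is at most $\max(k(\theta),G(\theta'))$. Letting $\theta\to0$ and $\theta'\to r_0$ proves \eqref{eq:kG}.

\medskip
\emph{Step 2. We show that $G(d_t)$ converges in $L^1(\mathcal T)$ to an indicator function.}
By Theorem \ref{th:mono}, the convex functions $\Delta_t$ decrease to a convex function $\Delta_\infty$. Their derivatives $h_t$ then converge almost everywhere, and boundedly, to the right derivative $h_\infty$ of $\Delta_\infty$, which is nondecreasing.

Fix $t$ and $p_2$, and set $f(p_1):=G(d_t(p_1,p_2))$ and $\alpha:=h_t(p_2)$. The function $f$ is nondecreasing on $(0,p_2)$ and takes values in $[0,1]$. Since $\int_0^{p_2}(1-f)=\alpha$, we have
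\[
\int_0^\alpha f=\int_\alpha^{p_2}(1-f).
\]
Either $f\le\frac12$ on $(0,\alpha)$, or $f\ge\frac12$ on $(\alpha,p_2)$. In both cases this common value is at most $2\int_0^{p_2}f(1-f)$. Therefore
\[
\int_0^{p_2}\big|f-\one_{\{p_1>\alpha\}}\big|\,dp_1\le4\int_0^{p_2}f(1-f)\,dp_1 .
\]
We integrate in $p_2$ and use \eqref{eq:kG} together with $h_t\to h_\infty$. This shows that $G(d_t)\to\one_{\mathcal A}$ in $L^1(\mathcal T)$, where $\mathcal A:=\{(p_1,p_2)\in\mathcal T:\ p_1>h_\infty(p_2)\}$.

\medskip
\emph{Step 3. We define the clusters.}
The function $G(d_t)$ is nondecreasing in $p_1$ and nonincreasing in $p_2$. Its value at a point thus lies between its averages over two small squares that have this point as a corner. Consequently $G(d_t)\to\one_{\mathcal A}$ at every point of $\mathcal T\setminus\partial\mathcal A$. The set $\mathcal T\cap\partial\mathcal A$ is negligible, since it is contained in the completed graph of the monotone function $h_\infty$. Hence for almost every pair, either $d_t\to0$ or $G(d_t)\to0$.

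Finally, the condition $Q_t(p_1)-Q_t(p_2)\to0$ is an equivalence relation on $(0,P)$, and its classes are intervals. We define the clusters as the interiors of the classes of positive length.
\end{proof}

\subsection{Speeds of the clusters}

Let $V(p)$ be the length of the cluster that contains $p$, and let $V(p)=0$ if there is none. Since $u(t,Q_t(p))=\int_0^PG(Q_t(p)-Q_t(p'))\,dp'$, Proposition \ref{prop:clusters} gives
\begin{equation}\label{eq:uV}
u(t,Q_t(\cdot))\to V\quad\text{in }L^1(0,P),\qquad E=\int_0^PV(p)\,dp .
\end{equation}

\begin{prop}\label{prop:speeds}
The clusters can be listed as $I_j=(P_{j-1},P_j)$, $1\le j<J+1$, where $J\in\N^*\cup\{\infty\}$, $P_0=0$, and the lengths $c_j:=P_j-P_{j-1}$ are nonincreasing. Set $P_*:=\sum_jc_j$. Then $Q_t(p)/t\to c_j$ for $p\in I_j$, and $Q_t(p)/t\to0$ for $p\in(P_*,P)$.
\end{prop}

\begin{proof}
We apply Lemma \ref{lem:levels} with $F=X$. By \eqref{eq:flux} and Fubini's theorem,
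\begin{equation}\label{eq:virial}
\Big|\frac{d}{dt}\int_0^P\chi\,Q_t\,dp-\int_0^P\chi(p)\,u(t,Q_t(p))\,dp\Big|\le\|\chi\|_\infty\,\mathcal R(t),
\qquad\mathcal R(t):=\iint_{\mathcal T}d_t\,g(d_t).
\end{equation}
We claim that $\frac1t\int_0^t\mathcal R\to0$. Write $\D=\iint_{\mathcal T}g(d_t)\,\Gamma_t$, where
\[
\Gamma_t(p_1,p_4):=\iint_{p_1<p_2<p_3<p_4}k\big(d_t(p_2,p_3)\big)\,dp_2dp_3 .
\]
By Proposition \ref{prop:clusters}, $\Gamma_t$ converges uniformly to a function $\Gamma_\infty$, which vanishes only when the interval $(p_1,p_4)$ is contained in a cluster. Fix $\varepsilon,L>0$. We recall that $rg(r)$ is bounded, and split $\mathcal T$ into three sets.
\begin{itemize}
\item On $\{\Gamma_\infty=0\}$, $d_t\to0$ almost everywhere, so the contribution to $\mathcal R(t)$ tends to $0$.
\item The set $\{0<\Gamma_\infty<\varepsilon\}$ contributes at most a constant times its measure, which tends to $0$ with $\varepsilon$.
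\item For large $t$, the set $\{\Gamma_\infty\ge\varepsilon\}$ contributes at most $2L\,\D(t)/\varepsilon+P^2\sup_{r\ge L}rg(r)$.
\end{itemize}
Since $\D$ is integrable, the claim follows by letting $t\to\infty$, then $L\to\infty$ and $\varepsilon\to0$.

By \eqref{eq:uV} and \eqref{eq:virial}, $Q_t/t\to V$ in the sense of distributions on $(0,P)$. Each $Q_t$ is nonincreasing, so $V$ agrees almost everywhere with a nonincreasing function. Moreover, the convergence is pointwise on every open interval on which $V$ is constant.

For each $\varepsilon>0$, the set $\{V\ge\varepsilon\}$ is a union of finitely many clusters. Up to a negligible set, it is also an interval with left endpoint $0$. This gives the announced listing. There is at least one cluster because $E>0$.
\end{proof}

\subsection{Convergence}

We can now prove the complete version of Theorem \ref{th:main}.

\begin{maintheorem}
Let $G$ satisfy Hypothesis \ref{hyp:G}, and let $\mu_t$ be a solution with mass $P>0$ and energy $E$. There exist $J\in\N^*\cup\{\infty\}$, heights $c_1\ge c_2\ge\dots>0$ and positions $x_j(t)$, $1\le j<J+1$, such that the following hold as $t\to\infty$.
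\begin{enumerate}[(i)]
\item $\sum_jc_j^2=E$ and $\sum_jc_j\le P$.
\item $x_j(t)/t\to c_j$, and $G(x_i(t)-x_j(t))\to0$ for $i\ne j$.
\item There are nonnegative measures $\lambda_t$ of mass $P-\sum_jc_j$ such that
\[
\rho\Big(\mu_t-\lambda_t,\ \sum_jc_j\delta_{x_j(t)}\Big)\to0\qquad\text{and}\qquad\sup_{x\in\R}\lambda_t([x,x+1])\to0 .
\]
\item $u(t,\cdot)-\sum_jc_jG(\cdot-x_j(t))\to0$ uniformly on $\R$. If $G$ is positive definite, this convergence also holds in the energy norm.
\end{enumerate}
\end{maintheorem}

\begin{proof}
Let $I_j$ and $c_j$ be given by Proposition \ref{prop:speeds}, and let $x_j(t)$ be the value of $Q_t$ at the midpoint of $I_j$. Point (i) follows from \eqref{eq:uV}. By Proposition \ref{prop:clusters}, $Q_t(p)-x_j(t)\to0$ for every $p\in I_j$. Point (ii) then follows from Propositions \ref{prop:clusters} and \ref{prop:speeds}, since $G$ is uniformly continuous.

Let $\lambda_t$ be the image under $Q_t$ of the Lebesgue measure on $(P_*,P)$. By dominated convergence,
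\[
\rho\Big(\mu_t-\lambda_t,\ \sum_jc_j\delta_{x_j(t)}\Big)\le\sum_j\int_{I_j}\min\big(2,|Q_t(p)-x_j(t)|\big)\,dp\to0 .
\]
The interval $(P_*,P)$ meets no cluster, so $E(\lambda_t)\to0$. By \eqref{eq:cells}, the mass that $\lambda_t$ gives to a cell tends to $0$ uniformly over the cells. This proves (iii), and also shows that $\|G*\lambda_t\|_{L^\infty}\to0$.

Set $\nu_t:=\mu_t-\sum_jc_j\delta_{x_j(t)}$. Since $G$ is bounded and Lipschitz, the preceding estimates give $\|G*\nu_t\|_{L^\infty}\to0$. Finally, $|E(\nu_t)|\le2P\,\|G*\nu_t\|_{L^\infty}\to0$, which completes the proof of (iv).
\end{proof}

By Proposition \ref{prop:basic}(v), the mirror statement holds as $t\to-\infty$, possibly with other heights.

\subsection{Number of pulsons}

The next proof uses a weighted energy estimate of the kind introduced by Martel and Merle \cite{MM01}.

\begin{theorem}\label{th:number}
If $J<\infty$, then $\sum_jc_j=P$, and $\mu_0$ has an atom of mass at least $c_J$ at the left end of its support. In particular, every initial measure without atoms produces infinitely many pulsons.
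\end{theorem}

\begin{proof}
Assume that $J<\infty$, and let $v:=c_J/2$. With $\kappa$ as in \eqref{eq:decay}, define
\[
\varphi(x):=\frac\kappa2\int_{-\infty}^xe^{-\kappa|y|}\,dy,\qquad\mathcal I(t):=\int\varphi(x-vt)\,u(t,x)\,d\mu_t(x).
\]
We use subscripts for values at the labels $\sigma_1,\sigma_2,\sigma_3$. For instance $\varphi_1=\varphi(X_1-vt)$ and $G_{13}=G(X_1-X_3)$. Differentiating as in \eqref{eq:internal} and renaming the labels, we find
\[
\dot{\mathcal I}=\int\varphi'_1\,(u_1-v)\,u_1\,w_1+\iiint(\varphi_3-\varphi_2)\,S_{12}\,G_{13}\,w_1w_2w_3 .
\]
We have $|\varphi(y)-\varphi(x)|\le\kappa^{-1}\varphi'(x)e^{\kappa|x-y|}$. Together with \eqref{eq:decay}, this gives
\[
\dot{\mathcal I}\le-v\int\varphi_1'u_1w_1+C\iiint\varphi_1'\,e^{-2\kappa|X_1-X_2|-2\kappa|X_1-X_3|}\,w_1w_2w_3 .
\]
Fix $\ell\in(0,r_0)$. Let $m_i$ be the mass of the $i$-th cell at time $t$, and let $\psi_i:=\varphi'(i\ell-vt)$. We use $3m_im_jm_l\le m_i^3+m_j^3+m_l^3$ and $\psi_i\le e^{\kappa\ell|i-j|}\psi_j$ to obtain
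\[
\dot{\mathcal I}\le\sum_i\psi_i\,m_i^2\,(Cm_i-\gamma v).
\]
By Theorem \ref{th:main}(iii), for large $t$ the cells at distance more than $1$ from all the points $x_j(t)$ satisfy $Cm_i\le\gamma v$. The other cells are at distance at least $c_Jt/4$ from $vt$. Hence $\dot{\mathcal I}\le Ce^{-\kappa c_Jt/4}$ for large $t$. Moreover $\mathcal I\le E$ and $\liminf\mathcal I\ge\sum_jc_j^2=E$. Integrating from $t$ to infinity, we get
\begin{equation}\label{eq:expo}
E-\mathcal I(t)\le Ce^{-\kappa c_Jt/4}.
\end{equation}

Suppose that $P_*<P$. By Proposition \ref{prop:speeds}, for large $t$ the interval $[-t,vt]$ carries a mass of at least $(P-P_*)/2$. This interval meets at most $Ct$ cells, and on it $1-\varphi(x-vt)\ge\frac12$. By \eqref{eq:cells} and the Cauchy--Schwarz inequality, $E-\mathcal I(t)\ge\gamma/t$. This contradicts \eqref{eq:expo}, so $P_*=P$.

It follows that $I_J=(P-c_J,P)$. By Theorem \ref{th:mono}, applied to the reflected solution of Proposition \ref{prop:basic}(v), the quantity
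\[
\iint_{P-c_J<p_1<p_2<P}k\big(d_t(p_1,p_2)\big)\,dp_1dp_2
\]
is nondecreasing in $t$. It is nonnegative and tends to $0$, so it vanishes at $t=0$. Thus $Q_0$ is constant on $I_J$.
\end{proof}

\section{Examples}

Hypothesis \ref{hyp:G} holds for the following kernels, all of which are positive definite.
\begin{itemize}
\item \emph{The Gaussian kernel} $G(x)=e^{-x^2/2}$, for which $g(r)=re^{-r^2/2}$.
\item \emph{The Sobolev kernels.} Let $G_n$ be the Green function of $(1-\partial_x^2)^n$, $n\ge1$, normalized by $G_n(0)=1$. For $n=1$ we have $g(r)=e^{-r}$. For $n\ge2$, the Fourier transform shows that $g(r)$ is a positive multiple of $rG_{n-1}(r)$. The function $G_{n-1}$ is log-concave, being a convolution of log-concave functions, and hence so is $g$.
\item \emph{The triangular kernel} $G(x)=(1-|x|)_+$, for which $g=\one_{[0,1)}$.
\end{itemize}
In the first two cases $g$ is Lipschitz, so Proposition \ref{prop:wp} covers all finite nonnegative measures. In the third it covers bounded densities. For the Sobolev kernels, Theorem \ref{th:main} states that the solutions of
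\[
\partial_tm+u\,\partial_xm+2m\,\partial_xu=0,\qquad m=(1-\partial_x^2)^nu\ge0,
\]
with finite total momentum converge to a train of pulsons in $H^n(\R)$.

The monotonicity formula also gives explicit information on the heights. For $p\in(0,P]$,
\[
p^2-2\Delta_0(p)\le p^2-2\Delta_\infty(p)=\sum_j|I_j\cap(0,p)|^2\le c_1p .
\]
Taking $p=P$ and using Theorem \ref{th:main}(i), we obtain $E/P\le c_1\le\sqrt E$. For example, let $G$ be the Gaussian kernel and let $\mu_0$ be a normal law with variance $s^2>0$. Then $P=1$ and $E=(1+2s^2)^{-1/2}$. The solution splits into infinitely many Gaussian pulses, and the height of the first lies between $(1+2s^2)^{-1/2}$ and $(1+2s^2)^{-1/4}$.

\appendix
\section{Appendix}
\subsection{Well-posedness of the macroscopic model}

\begin{proof}[Proof of Proposition \ref{prop:wp}]
Assume first that $g$ is Lipschitz. In the unknowns $(X-Q_0,\log w)$, the right-hand side of \eqref{eq:labels} is locally Lipschitz on the Banach space of pairs of bounded Borel functions. There is therefore a unique local solution. The bounds of Proposition \ref{prop:basic}(i) make it global. Log-concavity plays no role in this argument.

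Assume now that $\mu_0$ has a density bounded by $B$. We extend $g$ evenly to $\R$ and mollify it. This yields Lipschitz functions $g_n$ that converge to $g$ in $L^1$, with $\|g_n\|_\infty\le\|g\|_\infty$ and with total variation at most that of $g$. We associate with them the kernels $\int_{|x|}^\infty g_n$, and we set $g_\infty:=g$.

Consider any solution for one of these kernels. Its flow is bi-Lipschitz with constant $e^{\|g\|_\infty P|t|}$, and its weights are bounded by the same quantity. The density of $\mu_t$ is thus at most $Be^{2\|g\|_\infty P|t|}$.

Let $(X,w)$ and $(\tilde X,\tilde w)$ be solutions for $g_n$ and $g_l$, with $n,l\le\infty$, and set
\[
\eta(t):=\|X-\tilde X\|_\infty+\|\log w-\log\tilde w\|_\infty .
\]
We have $\int_\R\sup_{|s|\le2\eta}|g_l(r+s)-g_l(r)|\,dr\le4\eta\,\mathrm{Var}(g)$. Combined with the density bound, this gives, on bounded time intervals and for every $\sigma$,
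\[
\int_0^P\big|g_n(X(\sigma)-X(\sigma'))-g_l(\tilde X(\sigma)-\tilde X(\sigma'))\big|\,w(\sigma')\,d\sigma'\le C\big(\|g_n-g_l\|_{L^1}+\eta\big).
\]
The remaining differences between the two systems \eqref{eq:labels} obey the same bound, because the kernels are uniformly Lipschitz and differ by at most $\|g_n-g_l\|_{L^1}$. By Gronwall's lemma, $\eta\le C\|g_n-g_l\|_{L^1}$ on bounded time intervals.

Taking $n=l=\infty$ proves uniqueness. Taking $n,l<\infty$ shows that the solutions for $g_n$ form a Cauchy sequence. The last display, applied with $g$ in place of $g_l$ and the limit in place of $\tilde X$, shows that this limit solves \eqref{eq:labels}.
\end{proof}

\end{document}
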